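\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ms}{\mathcal{M}_s}
\newcommand{\Bm}{\mathcal{B}_\mu}
\newcommand{\erro}{\mathrm{err}^{\mathrm{one}}}
\newcommand{\erri}{\mathrm{err}^{\mathrm{int}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mypar}[1]{\medskip\noindent\textbf{#1.}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Factorization Mechanisms\\ Between Local and Central Differential Privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

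\begin{document}
\maketitle

\begin{abstract}
We determine the optimal error for answering linear queries when the data is divided among $m$ silos of $b$ records each, no server is trusted, and all communication must be differentially private for every record. The local model is the case $b=1$ and the central model is the case $m=1$. For every workload and all $m$ and $b$, up to polylogarithmic factors:
\begin{itemize}
\item The optimal maximum error of a one-round protocol is given by an approximate $\gamma_2$ norm of the workload. The approximation error is measured both entrywise and in $L_2$ of a worst-case measure, whose mass is the effective size of a silo.
\item The optimal error of a fully interactive protocol is given by a one-sided version of the same quantity. For $k$ queries, $O(\log k)$ rounds suffice.
\end{itemize}
Polynomial-time protocols attain both bounds. Each silo privately searches for a factorization that suits its own data and then runs the factorization mechanism. As a consequence, we obtain the optimal tradeoff between bias and variance for every workload in the central model.
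\end{abstract}

\section{Introduction}

Differential privacy~\cite{DMNS06} is usually studied under one of two assumptions about trust. In the central model a single curator sees all the records. In the local model~\cite{KLNRS08} each record is randomized before anyone else sees it. Much sensitive data is held in a way that fits neither. A hospital or a statistical agency is trusted with its own records, and with nobody else's. This is the \emph{federated}, or cross-silo, model~\cite{LR23,CCV24}, and the two classical models are its extreme cases.

We study \emph{linear queries}, which include counts, histograms, marginals and range queries. A line of work~\cite{HT10,NTZ13,Nik15,BBNS19,ENU20} seeks to express the optimal error of each workload of such queries through the geometry of its matrix. Edmonds, Nikolov and Ullman~\cite{ENU20} did so at two places: in the non-interactive local model, and in the central model once the dataset is large enough. In both places a \emph{factorization mechanism} is nearly optimal. In the federated model, minimax rates are known for particular estimation problems, such as convex optimization, nonparametric regression and functional means~\cite{LR23,CCV24,XLY24}, but we know of no result that covers general workloads. We therefore ask:
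\begin{quotation}
\noindent\emph{For a given workload, how does the best possible error depend on the way the data is divided, and which protocol achieves it?}
\end{quotation}
We answer this question up to polylogarithmic factors, for every workload, every number of silos and every silo size.
\begin{enumerate}
\item For \emph{one-round protocols}, we give a single formula for the optimal error that is valid all the way from the local to the central model, at every level of accuracy.
\item For \emph{fully interactive protocols}, we give a second formula. It differs from the first only in allowing a nonnegative slack of small average size.
\end{enumerate}
The intermediate range cannot be handled by combining the obvious methods. If every silo runs an optimal central mechanism, the biases of these mechanisms need not cancel. If every silo runs one fixed factorization, it wastes its ability to look at its own data. What is needed is the best central mechanism at \emph{every} level of bias.

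\subsection{Background: Silos and Factorizations}

\mypar{Queries and Silos}
A workload of $k$ linear queries over a universe $\X$ of size $N$ is a matrix $W\in\R^{k\times\X}$, with rows $W_v$. Silo $j\in[m]$ holds at most $b$ records, described by a histogram $h_j$. We put $n=mb$, and the goal is to estimate $\frac1n\sum_jWh_j$ in the $\ell_\infty$ norm. Everything the silos send must be $(\eps,\delta)$-differentially private with respect to a single record, where $\eps\le1$. Two combinations of these parameters govern the error:
\[
s=\max\{1,\eps b\},\qquad \sigma=\min\{1,\eps b\}\sqrt m .
\]
We think of $s$ as the effective size of a silo, and of $\sigma$ as the gain from averaging over silos.

\mypar{The Factorization Mechanism}
Given $W=RA$, a silo can add Gaussian noise to $Ah_j$ and multiply the result by $R$. The best choice of $R$ and $A$ is measured by
\[
\gamma_2(W)=\min\{\|R\|_{2\to\infty}\|A\|_{1\to2}:W=RA\},
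\]
and averaging over silos gives error about $\gamma_2(W)/(s\sigma)$. One may also factor $W-E$ and accept the residual $E$ as bias. The local theorem of~\cite{ENU20} says that for $b=1$ this is nearly optimal when $E$ is measured by its largest entry.

\mypar{A Localized Norm}
A silo with many records can privately correct most of the bias caused by $E$. The right measure of what remains turns out to be the following. Let $\Ms$ be the set of vectors $\mu\in\R_{\ge0}^\X$ with $\|\mu\|_1\le s$. For a row $e$ and a matrix $E$, define
\[
\|e\|_\mu=\max\Big\{\|e\|_\infty,\ \Big(\sum_x\mu_xe_x^2\Big)^{1/2}\Big\},\qquad \|E\|_\mu=\max_v\|E_v\|_\mu .
\]
The second term is the standard deviation of the query $e$ on a Poisson dataset with mean $\mu$.

\subsection{Our Results}

The notations $\widetilde O$, $\widetilde\Omega$ and $\widetilde\Theta$ hide powers of $\log(kNn/\delta)$. We assume that $0<\delta\le c/n^2$ for a small absolute constant $c$.

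\subsubsection{One-Round Protocols}

Define
\begin{equation}\label{eq:Gamma}
\Gamma(W)=\sup_{\mu\in\Ms}\ \inf_{E}\ \Big\{\frac{\gamma_2(W-E)}{\sigma}+\|E\|_\mu\Big\}.
\end{equation}

\begin{theorem}[Informal]\label{thm:one-informal}
For every $W$, $m$ and $b$, the optimal error of a one-round protocol is $\widetilde\Theta(\Gamma(W)/s)$. A protocol that runs in time polynomial in $k$, $N$ and $n$ achieves this error.
\end{theorem}

When $b=1$, the norm $\|E\|_\mu$ is just the largest entry of $E$, and we recover the local characterization of~\cite{ENU20} up to logarithmic factors. When $m=1$, the theorem covers maximum error in the central model at every dataset size. The earlier central characterizations that we know of require a large dataset~\cite{NTZ13,ENU20}, concern mean squared error~\cite{Nik15}, or lose a polynomial factor in the accuracy~\cite{BBNS19}.

The parameter $m$ also has a meaning for a single curator: it is the exchange rate between bias and variance. For a mechanism that estimates $Wh/b$ from at most $b$ records, let $\mathrm{bias}$ and $\mathrm{sd}$ denote its largest absolute bias and largest standard deviation, over all queries and datasets.

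\begin{corollary}[Bias and Variance]\label{cor:bv}
For every $W$, $b$ and $m$, the infimum of $\mathrm{bias}+\mathrm{sd}/\sqrt m$ over all $(\eps,\delta)$-differentially private mechanisms is $\widetilde\Theta(\Gamma(W)/s)$.
\end{corollary}

Nikolov and Tang~\cite{NT24} treated the unbiased end of this tradeoff, and Kamath et al.~\cite{KMRSSU23} studied it for the mean of a distribution on the real line.

\subsubsection{Interactive Protocols}

Let $W^\pm$ be the matrix whose rows are those of $W$ and of $-W$. With $G$ ranging over entrywise nonnegative matrices, define
\begin{equation}\label{eq:Gammaplus}
\Gamma^+(W)=\sup_{\mu\in\Ms}\ \inf_{E,\;G\ge0}\ \Big\{\frac{\gamma_2(W^\pm+G-E)}{\sigma}+\|E\|_\mu+\|G\mu\|_\infty\Big\}.
\end{equation}
Thus each query may be replaced by an upper and a lower envelope that are close to it on average under $\mu$. Such \emph{sandwiching} approximations are familiar from pseudorandomness~\cite{Baz09}. Taking $G=0$ shows that $\Gamma^+\le\Gamma$.

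\begin{theorem}[Informal]\label{thm:int-informal}
For every $W$, $m$ and $b$, the optimal error of a fully interactive protocol is $\widetilde\Theta(\Gamma^+(W)/s)$. A polynomial-time protocol with $O(\log k)$ rounds achieves this error.
\end{theorem}

For interactive \emph{local} privacy, the statistical query model gives characterizations up to polynomial factors~\cite{KLNRS08}. The general bounds of Chen and Rakhlin~\cite{CR25} have a gap that depends on the size of the model class. For $b=1$, the factors hidden in Theorem~\ref{thm:int-informal} do not depend on $N$.

\begin{remark}
For large $b$, some power of $\log N$ must separate $\Gamma/s$ from the optimal error. One-way marginals on $\{\pm1\}^k$ have $\Gamma\le\sqrt s$, yet for $m=\eps=1$ they require constant error once $k$ is somewhat larger than $b^2$~\cite{BUV14}. We do not claim that $\Gamma$ or $\Gamma^+$ can be computed efficiently; our protocols never need their values. Finally, our lower bounds are for worst-case datasets. We do not treat the problem in which all records are drawn independently from one distribution.
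\end{remark}

\subsubsection{Consequences for Specific Workloads}

In the following corollaries $\eps b\ge1$, so that $s=\eps b$ and $\sigma=\sqrt m$.

\begin{corollary}[Parities]\label{cor:parity}
For any $k$ distinct parities on $\{\pm1\}^d$, the optimal error, with or without interaction, is
\[
\widetilde\Theta\Big(\min\Big\{\frac1{\sqrt{\eps b}},\ \frac{\sqrt k}{\eps b\sqrt m}\Big\}\Big).
\]
\end{corollary}

So the error has a plateau. Until there are about $k/(\eps b)$ silos, it is essentially that of a single silo. Geometric workloads behave differently. Say that a $0/1$ workload has \emph{shatter exponent} $d$ if its rows form $O(r^d)$ distinct patterns on any $r$ columns, as halfspaces in $\R^d$ do.

\begin{corollary}[Range Queries]\label{cor:range}
Fix an integer $d\ge2$, and let $m\le(\eps b)^{d-1}$. Every workload with shatter exponent $d$ has one-round error $\widetilde O\big((\eps b)^{-1/2}(\eps n)^{-1/(2d)}\big)$. For some such workload this bound is tight, even with interaction.
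\end{corollary}

At $m=1$ this is the rate $(\eps n)^{-1/2-1/(2d)}$ known for halfspace counting~\cite{MN12}. At the other end of the range it reaches $1/(\eps b)$, and there one-round protocols can stall.

\begin{corollary}[Interaction]\label{cor:sep}
For every $m$ there is a workload of halfspaces in $\R^3$, with $k=N=m^{O(1)}$, whose one-round error is $\widetilde\Omega(1/(\eps b))$ and whose interactive error is $\widetilde O((\eps b\sqrt m)^{-2/5})$.
\end{corollary}

\subsection{Techniques}

\mypar{The mechanism}
A silo runs private multiplicative weights~\cite{HR10,HLM12} with a hypothesis $\mu$. It does not test $\mu$ against the workload. It solves the inner problem of~\eqref{eq:Gamma} at the current $\mu$ and tests only the rows of the residual $E$. Once these tests pass, it answers $E$ from $\mu$ and answers $W-E$ with unbiased Gaussian noise. There may be about $s$ updates, which is too many for composition. However, each test has small $L_2(\mu)$ norm, and a second-order term in the update shows that a typical record pays only $O(\log N)$ in total. Records that pay more are deferred to a later phase.

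Charging records individually goes back to~\cite{KMS21,FZ21}. Phases on a shrinking domain appear in the relative-error mechanism of Ghazi et al.~\cite{PREM}, which is the closest precursor of ours. Nikolov and Tang~\cite{NT26} combine factorizations with iterative updates for adaptive queries. The new feature here is that the factorization itself changes with the hypothesis.

\mypar{The lower bound}
As in~\cite{ENU20}, we turn dual solutions into hard distributions. We do this one query at a time, in the manner of the duality between linear estimators and two-point bounds~\cite{DL91,PW19}. A protocol assigns to each $x\in\X$ a vector in a Hilbert space, namely the change in likelihood caused by adding $x$ to a random silo. If a query cannot be approximated using these vectors, then it separates two distributions on datasets that the protocol cannot tell apart. This is not yet a contradiction, because the sampling fluctuation of the answer may far exceed the separation. We get around this by comparing the two \emph{posterior means} of the answer on a single transcript. The argument uses the product form of transcript probabilities, as in~\cite{BNO08,BGMNW16}, and so it allows arbitrary interaction.

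\mypar{Interaction}
Against an interactive protocol, one of the two distributions must be the same for all queries. This restricts the dual solutions to be at least $-\mu$, and the slack $G$ is the multiplier of that constraint. Conversely, the minimax theorem gives envelopes that are tight for half of the queries on every dataset. The server can see which half, and it repeats on the rest.

\section{Preliminaries}\label{sec:prelims}

\subsection{Norms}

We write $\|A\|_{1\to2}$ for the largest Euclidean norm of a column, and $\|R\|_{2\to\infty}$ for the largest Euclidean norm of a row. The function $\gamma_2$ is a norm, and it is the value of a semidefinite program~\cite{LS09a}. It does not change when rows are repeated or negated, and $\gamma_2(W)\le\sqrt k\max_{v,x}|W_{v,x}|$. For a set $C\subseteq\X$, the vector $h|_C$ is $h$ with the coordinates outside $C$ set to zero. For a signed measure $\rho$ and a function $F$, we write $\rho[F]=\int F\,d\rho$, and $\|\rho\|_1$ is the total mass of $|\rho|$.

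\subsection{Protocols and error}

In an \emph{interactive protocol}, the silos and the server broadcast messages in any order, using private and public coins. The transcript $\tau$ consists of the messages, the public coins and the server's coins. The output is a function of $\tau$. In a \emph{one-round} protocol each silo sends one message, which depends only on its data, its private coins and the public coins.

A protocol is \emph{$(\eps,\delta)$-DP} if, whenever one record is added to or removed from one silo, the probability of every set of transcripts grows from $p$ to at most $e^\eps p+\delta$. The convention with exactly $b$ records and replacement is equivalent up to constant factors in the privacy parameters: subtract one column of $W$ from all columns, and let that element stand for an absent record.

The \emph{error} of a protocol with output $y$ is
\[
\max_{h_1,\dots,h_m}\Big(\E\Big\|y-\frac1n\sum_jWh_j\Big\|_\infty^2\Big)^{1/2}.
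\]
Its \emph{per-query error} is the smaller quantity in which the maximum over queries is taken outside the expectation. Let $\erro(W)$ and $\erri(W)$ be the infima of the error over one-round and interactive $(\eps,\delta)$-DP protocols. Throughout, $L=\log(2kNn/\delta)$ and
\[
g=b/s=\min\{b,1/\eps\},\qquad\text{so that}\qquad \sigma=\eps g\sqrt m .
\]

\section{Federated DP: One-Round Protocols}\label{sec:one}

We first describe the mechanism run by each silo, and then prove the lower bound. Both are developed in enough generality to serve for interactive protocols in Section~\ref{sec:int}.

\subsection{Adaptive Factorization}

\begin{definition}
A \emph{$B$-oracle} for $W$ is a deterministic map that sends each $\mu\in\Ms$ to matrices $(R,A,E,G)$ with
\[
W+G=RA+E,\qquad \|A\|_{1\to2}\le1,\qquad \|R\|_{2\to\infty}\le\sigma B,\qquad \|E\|_\mu\le B .
\]
\end{definition}

In this section $G=0$. The mechanism uses the oracle but not the number $B$. It has privacy parameters $\eps'\le\eps$ and $\delta'\in[\delta/k,\delta]$, and we set
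\begin{gather*}
\ell=\ln(1/\delta'),\qquad H=\lceil\log_2s\rceil,\qquad \beta=2\ln(N+1),\qquad T=\lfloor2s\beta\rfloor+1,\\
\eta=\frac{\eps'}{5\eps\sqrt{\ell^2+\ell H(\beta+1)}},\qquad
\Delta=\frac{\ln((2k+1)s^2HT)}{\eta},\qquad
\varsigma=\frac{3\sqrt\ell}{\eps'g}.
\end{gather*}
The parameters $\eta$ and $\Delta$ are used only if $H\ge1$. On input $h$, let $\bar h=h/g$, so that $\|\bar h\|_1\le s$.

\mypar{The Mechanism}
Let $\X_0=\X$. For $i=0,\dots,H-1$, run the following phase.
\begin{enumerate}
\item Let $\mu$ be the uniform measure of total mass $s_i=s/2^i$ on $\X\cup\{\bot\}$, where $\bot$ is a dummy element. Let $C=\X_i$, and set a counter $c_x=0$ for each $x$.
\item Repeat the following at most $T$ times.
\begin{enumerate}
\item Call the oracle on the restriction of $\mu$ to $\X$. Form the $2k$ \emph{tests} $e=\pm E_v|_C/(2\|E_v\|_\mu)$, with $e_\bot=0$, and with $e=0$ if $E_v=0$.
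\item Give each test the score $\ip{e}{\bar h-\mu}$, and give an extra option \textsc{stop} the score $\Delta+1$. Select an option with probability proportional to $\exp(\eta\cdot\text{score})$. On \textsc{stop}, leave the loop.
\item If test $e$ was selected, multiply each $\mu_x$ by $\exp(e_x+e_x^2)$ and rescale $\mu$ to mass $s_i$. Add $e_x^2$ to each $c_x$, and remove from $C$ every $x$ with $c_x>\beta$.
\end{enumerate}
\item Let $C_i$ and $\mu_i$ be the final $C$ and the restriction of the final $\mu$ to $\X$. Let $\X_{i+1}=\X_i\setminus C_i$.
\end{enumerate}
Finally put $C_H=\X_H$ and $\mu_H=0$. Let $(R_i,A_i,E_i,G_i)$ be the oracle's answer on $\mu_i$, and output
\[
y=\sum_{i=0}^H\Big(R_i\big(A_i\bar h|_{C_i}+Z_i\big)+E_i\,\mu_i|_{C_i}\Big),\qquad Z_i\sim\mathcal N(0,\varsigma^2I)\ \text{independent}.
\]

The next lemma is proved in Appendix~\ref{ap:privacy}.

\begin{lemma}\label{lm:privacy}
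The mechanism is $(\eps',\delta')$-DP.
\end{lemma}

The sets $C_0,\dots,C_H$ partition $\X$, so the output splits as
\begin{equation}\label{eq:split}
y=W\bar h+\underbrace{\sum_iG_i\bar h|_{C_i}}_{\text{slack}}+\underbrace{\sum_iR_iZ_i}_{\text{noise}}+\underbrace{\sum_iE_i(\mu_i-\bar h)|_{C_i}}_{\text{residual}} .
\end{equation}

\begin{lemma}\label{lm:accuracy}
Given a $B$-oracle, $(\E\|\mathrm{residual}\|_\infty^2)^{1/2}=O((\eps/\eps')L^{7/2}B)$. If $m$ silos run the mechanism independently, the average $\xi$ of their noise and residual terms satisfies the same bound.
\end{lemma}

\begin{proof}
A selection falls more than $\Delta$ below the best score with probability at most $(2k+1)e^{-\eta\Delta}$. So with probability at least $1-s^{-2}$ this never happens. On this event every selected test has score at least $1$, and whenever \textsc{stop} is selected all tests have score at most $2\Delta+1$. We show by induction that then $\|\bar h|_{\X_i}\|_1\le s_i$ for all $i$.

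In phase $i$, extend $\bar h|_{\X_i}$ to a measure $a$ of mass $s_i$ by putting the missing mass on $\bot$. The potential $\Psi=\sum_xa_x\ln(a_x/\mu_x)$ is nonnegative and starts at no more than $s_i\ln(N+1)$. Each test is supported on $\X_i$ and satisfies $\|e\|_\infty\le\frac12$ and $\sum_x\mu_xe_x^2\le\frac14$. Since $\exp(u+u^2)\le1+u+3u^2$ for $|u|\le\frac12$, an update changes $\Psi$ by
\[
-\sum_xa_x(e_x+e_x^2)+s_i\ln\sum_x\frac{\mu_x}{s_i}\exp(e_x+e_x^2)
\le-\ip{e}{\bar h-\mu}-\sum_xa_xe_x^2+\frac34
\le-\frac14-\sum_xa_xe_x^2 .
\]
Hence there are fewer than $T$ updates, and the phase ends with \textsc{stop}. Moreover $\sum_xa_xc_x\le s_i\ln(N+1)$ at the end. By Markov's inequality the removed elements have $\bar h$-mass at most $s_i/2$, which completes the induction.

On this event each phase $i<H$ contributes at most $2B(2\Delta+1)$ to the $\ell_\infty$ norm of the residual. The last term contributes at most $B$, because $s/2^H\le1$. In all cases each term is at most $2sB$. Thus the root mean square of the residual is $O(H\Delta B+(H+1)B)$, and $H\Delta=O((\eps/\eps')L^{7/2})$.

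The bound passes to the average residual by the triangle inequality. Given all selections, each coordinate of the average noise is a centered Gaussian of variance at most
\[
(H+1)\sigma^2B^2\varsigma^2/m=9(H+1)\ell(\eps/\eps')^2B^2 .
\]
Taking the maximum over the $k$ coordinates costs a factor $O(\sqrt{\log 2k})$.
\end{proof}

Note that if $s=1$ then $H=0$, and the bound improves to $O((\eps/\eps')\sqrt{\ell\log2k}\,B)$.

\subsection{Embedding a Protocol in Hilbert Space}\label{sec:embed}

For the lower bound, fix an $(\eps,\delta)$-DP protocol, possibly interactive, with $0\le\delta\le c/n^2$. Fix also $\mu\in\Ms$.

\mypar{Replication}
Let $g_0=\min\{b,\lfloor1/\eps\rfloor\}$ and $t=\lfloor b/g_0\rfloor$. Then $s/2\le t\le b/g_0\le2s$. Give each silo at most $t$ records, repeat each record $g_0$ times, run the protocol and multiply its output by $b/g_0$. By group privacy, the new protocol is $(\eps_0,\delta_0)$-DP for
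\[
\eps_0=\min\{1,\eps b\}=\sigma/\sqrt m,\qquad \delta_0=3c/(mt)^2 .
\]
It estimates $\frac1m\sum_jWh_j$, and its per-query error $\alpha$ is at most $2s$ times that of the original. We work with this protocol from now on.

\mypar{Product Form}
Each message depends on the data of only one silo. Hence the probability of a transcript has the form $\prod_jp_j(\tau\mid h_j)$. We write sums over transcripts; for continuous messages, read densities and integrals. We often drop $\tau$ and view $p_j$ as a function of the dataset.

Under a product prior, the datasets are therefore independent given $\tau$. Let $w$ be a row of $W^\pm$, and let $\hat\theta(\tau)$ be the estimate for it. Let $M_j$ and $V_j$ be the posterior mean and variance of $\ip{w}{h_j}$. Then
\begin{equation}\label{eq:posterior}
\E\Big[\Big(\hat\theta-\frac1m\sum_jM_j\Big)^2+\frac1{m^2}\sum_jV_j\Big]\le\alpha^2 .
\end{equation}

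\begin{lemma}\label{lm:single}
Every row $w$ of $W^\pm$ satisfies $\|w\|_\infty\le\alpha\sqrt{12m}$.
\end{lemma}
\begin{proof}
Let each silo hold $\{x\}$ or nothing, with equal probability. Let $\Pi_0,\Pi_1$ be the laws of the transcript given the two values of $h_j$. Then
\[
\E V_j=\frac{w_x^2}{2}\sum_\tau\frac{\Pi_0\Pi_1}{\Pi_0+\Pi_1}\ge\frac{w_x^2}4\sum_\tau\min\{\Pi_0,\Pi_1\}\ge\frac{w_x^2}4e^{-1}(1-\delta_0)\ge\frac{w_x^2}{12}.
\]
Now apply~\eqref{eq:posterior}.
\end{proof}

\mypar{The Vectors}
Define a probability distribution $\pi$ on $\X\cup\{\bot\}$ by $\pi(x)=\mu_x/(4t)$ for $x\in\X$, so that $\pi(\bot)\ge\frac12$. A draw of $\bot$ adds no record. Let $\nu$ and $\bar\nu$ be the laws of the datasets formed by $t-1$ and by $t$ independent draws from $\pi$. Let $\nu_x$ be the law of $S+x$ for $S\sim\nu$. For $f\in\R^\X$, define the signed measure of total mass zero
\[
D_f=\sum_xf_x(\nu_x-\nu).
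\]
Let $1+a_{j,x}(\tau,S)$ be the ratio $p_j(S+x)/p_j(S)$ clipped to $[e^{-\eps_0},e^{\eps_0}]$, with $a_{j,x}=0$ if $p_j(S)=0$. Put
\[
r_{j,x}(\tau,S)=p_j(S+x)-(1+a_{j,x})\,p_j(S).
\]
Then $|a_{j,x}|\le2\eps_0$. By privacy, applied in both directions, for every $S$ and all datasets $h_i$ of the other silos,
\begin{equation}\label{eq:remainder}
\sum_\tau|r_{j,x}(\tau,S)|\prod_{i\ne j}p_i(\tau\mid h_i)\le2\delta_0 .
\end{equation}

Let $\kappa$ be a small absolute constant, and let $Q_0=(1-\kappa)\nu+\kappa\bar\nu$. Choose $j\in[m]$ uniformly, give silo $j$ a dataset $S\sim\nu$, give the other silos independent datasets from $Q_0$, and run the protocol. The random variables $A_x=a_{j,x}(\tau,S)/(2\eps_0)$ have $L_2$ norm at most $1$. They span a finite-dimensional Hilbert space, so we may regard them as the columns of a matrix $A$ with $\|A\|_{1\to2}\le1$.

In a one-round protocol, $a_{j,x}$ depends only on $S$, the public coins and the message of silo $j$. In that case $\|Af\|_2$ does not change if $Q_0$ is replaced by any other distribution. This is our only use of non-interactivity.

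\subsection{Hard Distributions}

Let $\Bm$ be the unit ball of the norm dual to $\|\cdot\|_\mu$. We write $f\circ w$ for the coordinatewise product.

\begin{lemma}\label{lm:hard}
For every $f\in\Bm$ there are distributions $P,Q$ on datasets of at most $t$ records, and a number $\lambda$ with $\Omega(1/\log2n)\le\lambda\le\kappa$, such that:
\begin{enumerate}
\item $Q\ge(1-2\kappa)\nu$ and $P\ge Q/2$. If $f\ge-\mu$, then $Q=Q_0$.
\item The measure $\rho=P-Q-\lambda D_f$ has $\|\rho\|_1\le\delta_0$, and $\lambda\|f\|_1\le\sqrt t$.
\item For every $w\in\R^\X$, the measure $\lambda D_{f\circ w}$ has a density $\chi$ with respect to $P$, with $P[\chi]=0$ and $P[\chi^2]\le9\|w\|_\infty^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f''_x$ be $f_x$ clipped to $[-\mu_x,\mu_x]$, and let $f'=f-f''$. Reading $0/0$ as $0$, the quantity $\sum_x(f''_x)^2/\mu_x+2\|f'\|_1$ is a sum of Huber losses, so it is convex in $f$. It is at most $2$ on the $\ell_1$ ball and on the ellipsoid $\sum_xf_x^2/\mu_x\le1$. Their convex hull is $\Bm$, so
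\[
\|f'\|_1\le1,\qquad \sum_x(f''_x)^2/\mu_x\le2,\qquad \|f''\|_1^2\le2\|\mu\|_1\le4t .
\]
In particular $\|f\|_1\le3\sqrt t$.

Put $\varphi(x)=f''_x/\pi(x)$ and $\varphi(\bot)=-\sum_xf''_x/\pi(\bot)$. Then $\pi[\varphi]=0$, $|\varphi|\le4t$ and $\pi[\varphi^2]\le16t$. By symmetry among the $t$ draws $X_1,\dots,X_t$, the density of $D_{f''}$ with respect to $\bar\nu$ is $Z=\frac1t\sum_i\varphi(X_i)$. This variable has variance at most $16$, and its summands are bounded by $4$. By Bernstein's inequality there is a $K$ with $1\le K=O(\log2n)$ and $\E\big[|Z|\mathbf 1_{|Z|>K}\big]\le\delta_0/2$. Let $\widetilde Z$ be $Z\mathbf 1_{|Z|\le K}$ minus its mean. Then $|\widetilde Z|\le2K$ and $\E|\widetilde Z-Z|\le\delta_0$.

Let $f^-=\max\{-f',0\}$ and $\lambda=\kappa/(4K)$, and define
\[
Q=(1-2\kappa)\nu+\kappa\bar\nu+\kappa(\nu+D_{f^-}),\qquad P=Q+\lambda\big(D_{f'}+\widetilde Z\bar\nu\big).
\]
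Since $\|f^-\|_1\le1$, the measure $\nu+D_{f^-}$ is a probability distribution, and so is $Q$. If $f\ge-\mu$, then $f^-=0$ and $Q=Q_0$. The measure $P$ has total mass one, and
\[
P-\frac Q2\ \ge\ \Big(\frac12-\kappa-\lambda\Big)\nu+\Big(\frac\kappa2-2K\lambda\Big)\bar\nu+\sum_x\Big(\frac\kappa2f^-_x+\lambda f'_x\Big)\nu_x\ \ge\ \lambda\sum_x|f'_x|\nu_x .
\]
This proves the first claim. The second holds because $\rho=\lambda(\widetilde Z-Z)\bar\nu$.

For the third, write
\[
\lambda D_{f\circ w}=\lambda\sum_xf'_xw_x\nu_x-\lambda\ip{f'}{w}\nu+\lambda Z^w\bar\nu,
\]
where $Z^w$ is defined from $f''\circ w$ as $Z$ was from $f''$, and has variance at most $16\|w\|_\infty^2$. The measure $P$ dominates each of $\lambda\sum_x|f'_x|\nu_x$, $\nu/4$ and $\kappa\bar\nu/2$. So the three terms have densities whose $L_2(P)$ norms are at most $\|w\|_\infty$ times $1$, $4\lambda$ and $\lambda\sqrt{32/\kappa}$, respectively. These numbers sum to at most $3$.
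\end{proof}

\subsection{Comparing Posterior Means}

The following lemma is the core of both lower bounds.

\begin{lemma}\label{lm:key}
Let $f\in\Bm$ satisfy $\sigma\|Af\|_2\le1$. Suppose that the protocol has one round, or that $f\ge-\mu$. Then $\ip wf\le O(\alpha\log2n)$ for every row $w$ of $W^\pm$.
\end{lemma}

\begin{proof}
Assume $\ip wf>0$, and take $P,Q,\lambda,\rho,\chi$ from Lemma~\ref{lm:hard}. Write $\E_Q$ and $\E_P$ for expectations when all silos draw independently from $Q$ or from $P$. Let $\psi_j(\tau,S)=\lambda\sum_xf_xa_{j,x}(\tau,S)$. For a transcript with $q_j:=Q[p_j]>0$ for all $j$, define
\[
\Lambda_j=\frac{P[p_j]}{q_j},\qquad
\bar\psi_j=\frac{\nu[p_j\psi_j]}{q_j},\qquad
I_j=\frac{\nu[p_j\psi_j^2]}{q_j},\qquad
z_j=\frac{|\rho|[p_j]+\lambda\sum_x|f_x|\,\nu[|r_{j,x}|]}{q_j}.
\]
The likelihood ratio of the transcript is $\prod_j\Lambda_j$, and $\Lambda_j\ge\frac12$. Since $\nu\le2Q$, we have $\bar\psi_j^2\le2I_j$.

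\emph{Step 1: the transcript carries little information.}
Either $Q=Q_0$ or the protocol has one round. In both cases the definition of $A$ gives
\[
\E_Q\sum_jI_j\le4\eps_0^2\lambda^2m\|Af\|_2^2\le4\lambda^2 .
\]
By~\eqref{eq:remainder} and Lemma~\ref{lm:hard}, $\E_Qz_j\le3\delta_0\sqrt t$. In Appendix~\ref{ap:orth} we check that the $\bar\psi_j$ are nearly orthogonal:
\begin{equation}\label{eq:orth}
|\E_Q\bar\psi_i\bar\psi_j|\le8\delta_0t\qquad(i\ne j).
\end{equation}
It follows that $\E_Q(\sum_j\bar\psi_j)^2\le8\lambda^2+24c$.

\emph{Step 2: the shift in one posterior mean.}
For any function $F$ of the dataset,
\[
p_j(S+x)F(S+x)-p_j(S)F(S)=p_j(S+x)\big(F(S+x)-F(S)\big)+\big(a_{j,x}p_j(S)+r_{j,x}\big)F(S).
\]
Multiply by $\lambda f_x$, sum over $x$ and average over $S\sim\nu$. Using $P-Q=\lambda D_f+\rho$, we get
\begin{equation}\label{eq:master}
\Big|(P-Q)[p_jF]-\lambda\sum_xf_x\,\nu\big[p_j(S+x)(F(S+x)-F(S))\big]-\nu[p_j\psi_jF]\Big|\le q_jz_j\|F\|_\infty .
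\end{equation}
With $F=1$ this reads $|\Lambda_j-1-\bar\psi_j|\le z_j$.

Next let $M_j^Q$ and $M_j^P$ be the posterior means of $\ip{w}{h_j}$ under the two priors, and let $V_j$ be the posterior variance under $Q$. Take $F(h)=\ip wh-M_j^Q$. The first term of~\eqref{eq:master} is then $\Lambda_jq_j(M_j^P-M_j^Q)$. The second is
\[
\lambda\sum_xf_xw_x\nu_x[p_j]=\lambda\ip wf\,\nu[p_j]+P[p_j\chi].
\]
The third is at most $q_j\sqrt{2I_jV_j}$ in absolute value, by Cauchy--Schwarz. Also $\|F\|_\infty\le2t\|w\|_\infty$. Let $\bar\chi_j=P[p_j\chi]/P[p_j]$ be the posterior mean of $\chi(h_j)$ under $P$. Dividing by $\Lambda_jq_j$ gives
\begin{equation}\label{eq:shift}
\Big|M_j^P-M_j^Q-\lambda\ip wf\frac{\nu[p_j]}{\Lambda_jq_j}-\bar\chi_j\Big|\le2\sqrt{2I_jV_j}+4t\|w\|_\infty z_j .
\end{equation}

\emph{Step 3: a transcript that is typical under both priors.}
Consider the following conditions on $\tau$.
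\begin{enumerate}
\item[(a)] $(\hat\theta-\frac1m\sum_jM_j^Q)^2+\frac1{m^2}\sum_jV_j\le10\alpha^2$.
\item[(b)] $\sum_jI_j+|\sum_j\bar\psi_j|+\sum_jz_j\le\frac1{100}$.
\item[(c)] $\frac tm\sum_jz_j\le1/\sqrt m$.
\item[(d)] $\frac1m\sum_j\nu[p_j]/q_j\ge\frac12$.
\item[(e)] $(\hat\theta-\frac1m\sum_jM_j^P)^2\le40\alpha^2$ and $(\frac1m\sum_j\bar\chi_j)^2\le360\|w\|_\infty^2/m$.
\end{enumerate}
If $\kappa$ and $c$ are small enough, each of (a)--(d) fails with $Q$-probability at most $\frac1{10}$, by Markov's inequality. For (a) use~\eqref{eq:posterior}, and for (b) and (c) use Step~1. For (d), note that $1-(1-2\kappa)\nu[p_j]/q_j$ is nonnegative and has mean $2\kappa$.

The average $\frac1m\sum_j\bar\chi_j$ is a conditional expectation of $\frac1m\sum_j\chi(h_j)$, so its second moment under $P$ is at most $9\|w\|_\infty^2/m$. Together with~\eqref{eq:posterior}, this shows that (e) fails with $P$-probability at most $\frac1{20}$. Condition (b) implies $|\Lambda_j-1|\le\frac12$ for all $j$, and
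\[
\ln\prod_j\Lambda_j\ge\sum_j(\Lambda_j-1)-\sum_j(\Lambda_j-1)^2\ge-0.06>-\ln2 .
\]
So the event that (b) holds and (e) fails has $Q$-probability at most $\frac1{10}$.

Hence some transcript satisfies all five conditions. Average~\eqref{eq:shift} over $j$ for this transcript. By (a) and (e), the two averaged posterior means differ by $O(\alpha)$. By (a) and (b),
\[
\frac1m\sum_j\sqrt{I_jV_j}\le\frac1m\Big(\sum_jI_j\sum_jV_j\Big)^{1/2}\le\alpha .
\]
Using (c), (d), (e) and $\Lambda_j\le\frac32$, we obtain $\frac13\lambda\ip wf\le O(\alpha+\|w\|_\infty/\sqrt m)$. The right side is $O(\alpha)$ by Lemma~\ref{lm:single}, and $1/\lambda=O(\log2n)$.
\end{proof}

\subsection{The Characterization}

\begin{theorem}[Formal version of Theorem~\ref{thm:one-informal}]\label{thm:one}
There is an absolute constant $c>0$ such that, for all $W$, $m$, $b$, $\eps\in(0,1]$ and $\delta\in(0,c/n^2]$,
\[
\Omega\Big(\frac{\Gamma(W)}{s\log2n}\Big)\le\erro(W)\le O\Big(\frac{L^4\,\Gamma(W)}s\Big).
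\]
The upper bound is achieved in polynomial time. The lower bound holds even for per-query error, and also for $\delta=0$.
\end{theorem}

\begin{proof}
The inner problem of~\eqref{eq:Gamma} is a semidefinite program. Solving it within a factor of two gives a $2\Gamma(W)$-oracle with $G=0$. Each silo runs the mechanism with $(\eps',\delta')=(\eps,\delta)$ and sends $y_j$, and the server outputs $\frac1{sm}\sum_jy_j$. Since $n=smg$, the upper bound follows from~\eqref{eq:split} and Lemmas~\ref{lm:privacy} and~\ref{lm:accuracy}. Each silo calls the oracle $O(HT+1)$ times.

For the lower bound, fix a one-round protocol and $\mu\in\Ms$, and construct $A$ as in Section~\ref{sec:embed}. The set $\Bm$ is compact and convex. So for each row $w$ of $W$, the minimax theorem gives
\begin{align*}
\inf_u\Big\{\frac{\|u\|_2}\sigma+\|w-A^\top u\|_\mu\Big\}
&=\max_{f\in\Bm}\inf_u\Big\{\frac{\|u\|_2}\sigma+\ip{w-A^\top u}{f}\Big\}\\
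&=\max\{\ip wf:f\in\Bm,\ \sigma\|Af\|_2\le1\}.
\end{align*}
This is $O(\alpha\log2n)$ by Lemma~\ref{lm:key}. Take near-optimal vectors $u$ as the rows of $R$, and put $E=W-RA$. Then $\gamma_2(W-E)/\sigma+\|E\|_\mu=O(\alpha\log2n)$. Since $\mu$ was arbitrary and $\alpha$ is at most $2s$ times the per-query error, the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bv}]
If $m$ silos run a mechanism independently and the server averages, the per-query error is at most $\mathrm{bias}+\mathrm{sd}/\sqrt m$. So the lower bound follows from Theorem~\ref{thm:one}. For the upper bound, use the mechanism $y/s$. In~\eqref{eq:split} the noise is centered and has standard deviation $\widetilde O(\sqrt m\,\Gamma)$ in each coordinate, and the residual has root mean square $\widetilde O(\Gamma)$.
\end{proof}

\section{Federated DP: Interactive Protocols}\label{sec:int}

For the upper bound we need envelopes whose slack is small on \emph{every} element of the universe, on average over a given set of queries. For $V\subseteq[k]$, let $V^\pm$ be the corresponding $2|V|$ rows of $W^\pm$. The negation of row $v$ has index $-v$.

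\begin{lemma}\label{lm:envelope}
For every nonempty $V\subseteq[k]$ there is a polynomial-time $B$-oracle for $W^\pm$, with $B=4\Gamma^+(W)$, whose matrices $G$ are nonnegative and satisfy
\begin{equation}\label{eq:slack}
\frac1{|V^\pm|}\sum_{v\in V^\pm}G_{v,x}\le\frac Bs\qquad\text{for all }x\in\X .
\end{equation}
\end{lemma}

\begin{proof}
Given $\mu$, consider the semidefinite program
\[
\inf_{E,\;G\ge0}\ \max_{\mu'\in\Ms}\ \Big\{\frac{\gamma_2(W^\pm+G-E)}\sigma+\|E\|_\mu+\frac1{|V^\pm|}\sum_{v\in V^\pm}(G\mu')_v\Big\}.
\]
The maximum of the last term is $s$ times the largest left side of~\eqref{eq:slack}. The objective is convex in $(E,G)$ and affine in $\mu'$, so we may exchange the infimum and the maximum. For fixed $\mu'$, let $\mu''=(\mu+\mu')/2\in\Ms$. Then $\|E\|_\mu\le\sqrt2\|E\|_{\mu''}$ and $\|G\mu'\|_\infty\le2\|G\mu''\|_\infty$. So the value of the program is at most $2\Gamma^+(W)$, and it suffices to solve it within a factor of two.
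\end{proof}

\begin{theorem}[Formal version of Theorem~\ref{thm:int-informal}]\label{thm:int}
Under the assumptions of Theorem~\ref{thm:one},
\[
\Omega\Big(\frac{\Gamma^+(W)}{s\log2n}\Big)\le\erri(W)\le O\Big(\frac{L^5\,\Gamma^+(W)}s\Big).
\]
The upper bound is achieved in polynomial time with $\lfloor\log_2k\rfloor+1$ rounds. If $\eps b\le1$, the factor $L^5$ can be replaced by $\log^2(2k)\sqrt{\log(2k/\delta)}$.
\end{theorem}

\begin{proof}
Let $J=\lfloor\log_2k\rfloor+1$, and start with $V=[k]$. In each round, every silo runs the mechanism on $W^\pm$ with the oracle of Lemma~\ref{lm:envelope} and with $(\eps',\delta')=(\eps/J,\delta/J)$. Let $\bar y$ be the average of their outputs. The server takes the $\lceil|V|/2\rceil$ queries $v\in V$ with the smallest values of $\bar y_v+\bar y_{-v}$, answers each by $\bar y_v/s$, and removes them from $V$. After $J$ rounds $V$ is empty. Privacy follows by composition.

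Fix a round, and let $\theta=\frac1m\sum_jW^\pm\bar h_j$. By~\eqref{eq:split}, $\bar y=\theta+u+\xi$, where $u\ge0$ is the average slack and $\xi$ is as in Lemma~\ref{lm:accuracy}. Each $\bar h_j$ has mass at most $s$, so~\eqref{eq:slack} shows that $u$ has average at most $B$ over $V^\pm$. Hence $u_v+u_{-v}\le4B$ for at least $\lceil|V|/2\rceil$ of the queries in $V$. Since $\theta_v+\theta_{-v}=0$, every query that the server takes satisfies $u_v+u_{-v}\le4B+4\|\xi\|_\infty$. Therefore $|\bar y_v-\theta_v|\le4B+5\|\xi\|_\infty$.

Lemma~\ref{lm:accuracy} bounds the root mean square of $\|\xi\|_\infty$ by $O(JL^{7/2}B)$, and the maximum over rounds costs a factor $\sqrt J$. This proves the upper bound. For $\eps b\le1$, use the improved bound noted after that lemma.

For the lower bound, fix an interactive protocol and $\mu\in\Ms$. For each row $w$ of $W^\pm$, the minimax theorem gives
\[
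\inf_{u,\;\gamma\ge0}\Big\{\frac{\|u\|_2}\sigma+\|w+\gamma-A^\top u\|_\mu+\ip\gamma\mu\Big\}
=\max\{\ip wf:f\in\Bm,\ \sigma\|Af\|_2\le1,\ f\ge-\mu\}.
\]
This is $O(\alpha\log2n)$ by Lemma~\ref{lm:key}. Take near-optimal $u$ and $\gamma$ as the rows of $R$ and $G$, and put $E=W^\pm+G-RA$. This shows that $\Gamma^+(W)=O(\alpha\log2n)$.
\end{proof}

\section{Applications of the Characterizations}

In this section $\eps b\ge1$. Our lower bounds on $\Gamma^+$ come from the following spectral certificate.

\begin{lemma}\label{lm:cert}
Let $U\in\R^{k\times\X}$ have all entries at least $-1$. Then
\[
\frac1{kN}\sum_{v,x}W_{v,x}U_{v,x}\le\Gamma^+(W)\Big(\frac{\sigma\|U\|_{2\to2}}{\sqrt{kN}}+\frac{\|U\|_{2\to\infty}}{\sqrt{sN}}+\frac1s\Big).
\]
\end{lemma}

\begin{proof}
Let $\mu$ be uniform with mass $s$. Take any $E,G$ in~\eqref{eq:Gammaplus}, with objective value $B$, and restrict to the rows of $W$ to get $W=\widetilde W+E-G$. We pair each term with $U/(kN)$. The trace norm of $\widetilde W$ is at most $\gamma_2(\widetilde W)\sqrt{kN}\le\sigma B\sqrt{kN}$, which gives the first term. Each row of $E$ has Euclidean norm at most $B\sqrt{N/s}$, which gives the second. Finally $-G_{v,x}U_{v,x}\le G_{v,x}$, and each row of $G$ has average at most $B/s$.
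\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:parity}]
Choosing $E=W$ or $E=0$ gives $\Gamma\le\min\{\sqrt s,\sqrt k/\sigma\}$. The rows of $W$ are orthogonal and have norm $\sqrt N$. So Lemma~\ref{lm:cert} with $U=W$ gives $1\le\Gamma^+(\sigma/\sqrt k+2/\sqrt s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
Let $B=s^{1/2}(sm)^{-1/(2d)}$, which is at least $1$ by assumption. A chaining argument, given in Appendix~\ref{ap:chain}, shows that $\Gamma=O(B\sqrt{\log2s})$.

For tightness, choose a prime $q$ between $(sm)^{1/d}$ and $2(sm)^{1/d}$. Let $\X=\mathbb F_q^d$, and take as queries the $q^d$ hyperplanes $x_d=\ip{a}{(x_1,\dots,x_{d-1})}+a_0$. The trace of a hyperplane on a set is determined by at most $d$ of its points, so the shatter exponent is $d$. Let $U_{v,x}=qW_{v,x}-1$. Two non-parallel hyperplanes meet in $q^{d-2}$ points. Hence $UU^\top$ is block diagonal, with blocks $q^{d+1}I-q^d\mathbf 1\mathbf 1^\top$ of size $q$. Thus $\|U\|_{2\to2}=q^{(d+1)/2}$ and $\|U\|_{2\to\infty}\le\sqrt{qN}$. The left side in Lemma~\ref{lm:cert} is $1-1/q$, so
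\[
\Gamma^+=\Omega\big(\min\{q^{(d-1)/2}/\sqrt m,\ \sqrt{s/q}\}\big)=\Omega(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
Hatami, Hosseini and Lovett~\cite{HHL20} construct $N\times N$ matrices $W_{v,x}=\operatorname{sign}\ip{a_v}{b_x}$, with $a_v,b_x\in\R^3$, whose discrepancy is $N^{-\Omega(1)}$. By~\cite{LS09b}, any matrix within $\frac12$ of $W$ in every entry has $\gamma_2$ norm at least a constant times the inverse discrepancy. For a suitable $N=m^{O(1)}$ this is at least $\sigma$, and then $\Gamma\ge\frac12$.

Now fix $\mu\in\Ms$ and $r\ge1$, and give the plane orthogonal to $b_x$ the weight $\mu_x$. By the weighted cutting theorem (see~\cite{Mat02}), $\R^3$ can be divided into $O(r^3)$ generalized simplices such that the planes crossing the interior of each have weight at most $s/r$. After a small perturbation, each $a_v$ lies in the interior of a simplex. In rows $v$ and $-v$ of $W^\pm$, raise to $+1$ the entries of the planes that cross this simplex. The resulting matrix $W^\pm+G$ has $O(r^3)$ distinct rows, and $\|G\mu\|_\infty\le2s/r$. Hence $\Gamma^+=O(r^{3/2}/\sigma+s/r)$, and we take $r=(s\sigma)^{2/5}$.
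\end{proof}

\section*{Appendix}
\renewcommand\thesubsection{\Alph{subsection}}
\setcounter{subsection}{0}

\subsection{Privacy of the mechanism}\label{ap:privacy}

\begin{proof}[Proof of Lemma~\ref{lm:privacy}]
The output is a function of the sequence of selections and of the vectors $A_i\bar h|_{C_i}+Z_i$. Let $p$ and $q$ be the joint densities of these on two neighboring datasets, taken in either order, that differ in the element $x$. We bound a moment of $q/p$, as in R\'enyi differential privacy~\cite{Mir17}. Let $r=1+2\ell/\eps'\le3\ell/\eps'$.

Selections occur only if $s>1$, and then $1/g=\eps$. Given the earlier selections, the two laws of the next one satisfy $q'=p'e^{u}/\E_{p'}e^{u}$. Here $u=\pm\eta\eps e_x$ for a test $e$, and $u=0$ for \textsc{stop}. We have $r|u|\le\frac12$, and $\exp(a-a^2)\le1+a$ for $|a|\le\frac12$. Together with Jensen's inequality, this gives
\[
\E_{p'}\Big[(q'/p')^re^{-r^2u^2}\Big]\le\frac{1+r\,\E_{p'}u}{(\E_{p'}e^u)^r}\le1 .
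\]
So the product of the factors $(q'/p')^re^{-r^2u^2}$ over all selections has expectation at most $1$. In each phase, tests vanish at $x$ as soon as its counter exceeds $\beta$. Hence on every run
\[
\sum u^2\le\eta^2\eps^2H(\beta+1)\le\eps'^2/(25\ell).
\]
Given the selections, $x$ lies in exactly one set $C_i$. So only one Gaussian vector changes, and its mean moves by at most $1/g$. This multiplies the $r$th moment by at most $\exp(r^2/(2g^2\varsigma^2))=\exp(r^2\eps'^2/(18\ell))$. Altogether,
\[
\E_p(q/p)^r\le\exp\Big(\frac{r^2\eps'^2}{\ell}\Big(\frac1{25}+\frac1{18}\Big)\Big)\le e^\ell .
\]
By Markov's inequality, $\Pr_q[q/p>e^{\eps'}]\le e^{-(r-1)\eps'}e^\ell=\delta'$, which implies $(\eps',\delta')$-DP.
\end{proof}

\subsection{Near-orthogonality}\label{ap:orth}

\begin{proof}[Proof of~\eqref{eq:orth}]
Let $\phi=\lambda\|f\|_1\le\sqrt t$. Then $|\psi_j|\le2\phi$ and $\|\lambda D_f\|_1\le2\phi$. If $q_i=0$ then $\nu[p_i]=0$, so we may sum over all transcripts in
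\[
\E_Q\bar\psi_i\bar\psi_j=\sum_\tau\nu[p_i\psi_i]\;\nu[p_j\psi_j]\prod_{l\ne i,j}q_l .
\]
By definition, $\nu[p_i\psi_i]=\lambda D_f[p_i]-\lambda\sum_xf_x\nu[r_{i,x}]$. Replace the first factor by $\lambda D_f[p_i]$. Since $|\nu[p_j\psi_j]|\le2\phi\,\nu[p_j]$, inequality~\eqref{eq:remainder} shows that the sum changes by at most $4\delta_0\phi^2$. Then replace the second factor by $\lambda D_f[p_j]$. Since $\|\lambda D_f\|_1\le2\phi$, the sum again changes by at most $4\delta_0\phi^2$. What remains is $\lambda^2\sum_\tau D_f[p_i]D_f[p_j]\prod_lq_l$. This is zero, because transcript probabilities sum to one for all fixed inputs and $D_f$ has total mass zero.
\end{proof}

\subsection{Chaining}\label{ap:chain}

We prove the upper bound in Corollary~\ref{cor:range}. By Haussler's packing lemma~\cite{Hau95,Mat99}, for every probability distribution $\pi$ on $\X$, a set of rows at pairwise $L_1(\pi)$ distance at least $\zeta$ has size $O(\zeta^{-d})$.

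Let $\mu$ have mass $s'\le s$. If $s'\le B^2$, take $E=W$, so that $\|E\|_\mu\le B$. Otherwise let $\pi=\mu/s'$ and $r=\lceil\log_2(s'/B^2)\rceil$. For $0\le i\le r$, choose a maximal $2^{-i}$-separated set $\mathcal N_i$ of rows. For $i\ge1$, give each member of $\mathcal N_i$ a parent in $\mathcal N_{i-1}$ at distance at most $2^{1-i}$.

Let the rows of $A$ be the members of $\mathcal N_0$ and all differences between a member and its parent. Then $W=RA+E$, where each row of $R$ consists of $r+1$ ones and otherwise zeros. The entries of $E$ lie in $\{0,\pm1\}$, and $\sum_x\mu_xE_{v,x}^2\le s'2^{-r}\le B^2$. The average under $\pi$ of the squared norm of a column of $A$ is
\[
O\Big(\sum_{i\le r}2^{id}2^{-i}\Big)=O\big((s'/B^2)^{d-1}\big).
\]
The columns whose squared norm is at most twice this average carry at least half of the mass. Use this decomposition on them, and repeat the construction on the remaining columns.

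There are $O(\log2s)$ blocks of columns, and their $\gamma_2$ bounds decrease geometrically. Altogether $\|E\|_\mu=O(B\sqrt{\log2s})$ and
\[
\gamma_2(W-E)=O\big(\sqrt{\log2s}\,(s/B^2)^{(d-1)/2}\big).
\]
Our choice of $B$ makes $(s/B^2)^{(d-1)/2}=\sigma B$, so $\Gamma=O(B\sqrt{\log2s})$. \qed

\end{document}
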